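\documentclass{elsarticle}
\usepackage{amssymb, amsmath}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newdefinition{rmk}[thm]{Remark}
\newdefinition{exam}[thm]{Example}
\newproof{proof}{Proof}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\spn}{\operatorname{spn}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}_{\mathrm f}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bx}{\mathbf x}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\eps}{\epsilon}
\newcommand{\done}{\hfill $\square$}

\begin{document}
\begin{frontmatter}

\title{The threshold of the local-global principle for positive ternary quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
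Let $f$ be a positive ternary quadratic polynomial of discriminant $D$, and let $\lambda$ be the average number of representations of $n$ over the genus of $f$. If $\lambda$ is close to zero, then almost no class in the genus represents $n$. We prove that once $\lambda$ exceeds $(nD)^{C/\log\log nD}$, almost every class has the number of representations predicted by its spinor genus, up to an error $o(\lambda)$. No arithmetic condition is placed on $n$, on the discriminant or on the conductor. It follows that $O_\eps(\log\log D)$ classes together represent every admissible number beyond $D^{1+\eps}$. In contrast, any $o(\log D/\log\log D)$ classes miss an admissible number of size $D^{1-\eps}$. The proofs combine a form of Linnik's basic lemma that is uniform over all lattice cosets with the recent zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\end{frontmatter}

\section{Introduction}

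Let $f(\bx)=Q(\bx+\bv)$, where $Q$ is a positive definite rational quadratic form in three variables and $\bv\in\q^3$. Every rational ternary quadratic polynomial with positive definite quadratic part has this shape once its constant term is adjusted. We call $f$ \emph{normalized} if its coefficients, apart from the constant term, are relatively prime integers; a unique positive multiple of $f$ is normalized. The \emph{discriminant} $D$ is then the determinant of the Hessian of $f$, a positive even integer. The \emph{conductor} is the order of $\bv$ in $\q^3/\z^3$. The basic problem of the subject is to decide when the equation
\begin{equation}\label{basic}
f(\bx)=n,\qquad n>0,
\end{equation}
has a solution over $\z$, given that it has one over every $\z_p$.

A polynomial for which this always happens is called \emph{regular}. Watson \cite{watson} proved that there are only finitely many regular ternary forms up to scaling and equivalence, and the candidates are listed in \cite{jks}. Chan and Oh \cite{co} proved the analogue for triangular forms, and Chan and Ricci \cite{cr} for polynomials of any fixed conductor; see \cite{hk,kim} for polygonal forms. On the other hand, by the work of Iwaniec \cite{iw} and of Duke and Schulze-Pillot \cite{dsp}, the local conditions do suffice for large $n$, apart from known obstructions coming from anisotropic primes and spinor genera. For polynomials see \cite{kk}. These two groups of results leave open the question of where the local-global principle begins to hold.

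\begin{exam}
Let $N\equiv1$ mod $4$ be prime and $f=x_1^2+x_2^2+Nx_3^2$, so that $D=8N$. Every positive $n\equiv 1$ mod $4$ is represented over every $\z_p$. Below $N$, however, $f$ represents only sums of two squares. So the principle cannot begin before $n$ has the size of $D$.
\end{exam}

One expects it to begin at about that point, since the expected number of solutions of \eqref{basic} is roughly $\sqrt{n/D}$. Estimates for modular forms apply only when $n$ exceeds a large power of $D$ \cite{duke}. Even for the forms attached to the maximal orders of a quaternion algebra of prime discriminant, the range in \cite{lmy} is $n>D^{9+\eps}$. Near the expected threshold, Ellenberg, Michel and Venkatesh \cite[Theorem 1.8]{emv} treated almost all congruence conditions on a sum of three squares, for squarefree $n\equiv\pm1$ mod $5$. Humphries and Radziwi\l\l\ \cite{hr} treated almost all thin annuli on the sphere.

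In this paper we reach the threshold for every $n$ and almost every class in every genus. By a \emph{class} we mean an orbit under the substitutions $\bx\mapsto\bx T+\bu$ with $T\in\mathrm{SL}_3(\z)$ and $\bu\in\z^3$. The \emph{genus} of $f$ consists of the positive polynomials related to $f$ in this way over every $\z_p$. As usual, each class receives a weight inversely proportional to its number of automorphisms. Proportions, random choices and the average $\E_g$ over the genus all refer to these weights. Let $r(n,g)$ be the number of integral solutions of $g(\bx)=n$, and let $r(n,\spn g)$ be its average over the spinor genus of $g$. We put
$$\lambda=\E_g\,r(n,g),\qquad \Delta=2nD.$$
By Siegel's formula, $\lambda$ is a product of local densities. The proportion of classes that represent $n$ is obviously at most $\lambda$. Our main result is a converse.

\begin{thm}\label{main}
There are absolute constants $C$ and $\Delta_0$ with the following property. Let $f$ be a normalized positive ternary quadratic polynomial and let $n\ge1$. If $\Delta\ge\Delta_0$ and $\lambda\ge\Delta^{C/\log\log\Delta}$, then
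$$\E_g\left(\frac{r(n,g)-r(n,\spn g)}{\lambda}\right)^2\le\lambda^{-1/(100\log\log\Delta)}.$$
\end{thm}

The conductor is arbitrary, and $n$ may have large square factors or large factors in common with $D$. The spinor genus cannot be omitted in this generality, but $r(n,\spn g)=\lambda$ as soon as $\ord_p n$ is odd for some prime $p\nmid D$.

The saving in Theorem \ref{main} is large enough to handle all $n$ at once. Call $n\ge1$ \emph{admissible} if
\begin{enumerate}
\item[(i)] for every prime $p$, equation \eqref{basic} has a solution over $\z_p$ at which the gradient of $f$ is not divisible by $p$ (by $4$, if $p=2$);
\item[(ii)] $\ord_p n$ is odd for some prime $p\nmid D$.
\end{enumerate}
For a quadratic form, every locally represented squarefree $n>1$ prime to $D$ is admissible.

\begin{thm}\label{above}
Let $0<\eps\le1$, and let $f$ be normalized with $D$ sufficiently large in terms of $\eps$. Choose $\lceil3000\,\eps^{-1}\log\log D\rceil$ classes independently at random from the genus of $f$. With probability at least $1-D^{-2}$, every admissible $n\ge D^{1+\eps}$ is represented by one of them.
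\end{thm}

The exponent $1$ is best possible in every genus, even if many more classes are allowed.

\begin{thm}\label{below}
Let $0<\eps\le\frac14$, and let $f$ be normalized with $D$ sufficiently large in terms of $\eps$. Given at most $\frac{\eps}{250}\log D/\log\log D$ classes in the genus of $f$, there is an admissible $n\in[D^{1-\eps},2D^{1-\eps}]$ that none of them represents.
\end{thm}

For a single class, Theorem \ref{below} gives the finiteness theorem of Chan and Ricci with no hypothesis on the conductor. We do not prove that an \emph{individual} polynomial represents every admissible $n\ge D^{1+\eps}$. The only ingredient of our proofs that is not classical is the zero-free half-plane of the recent preprint \cite{openai}, which we use through Lemma \ref{primes} alone.

The plan goes back to Linnik \cite{linnik}: bound the second moment of $r(n,g)$ from above, then use primes that split in $\q(\sqrt{-\Delta})$ to turn this upper bound into equidistribution. Modern accounts of the first step, his ``basic lemma'', are in \cite{emv,wy}, and Khayutin \cite{kh} estimates a related correlation by sieve methods. Many small split primes are used in \cite{ve,bbr}, and raising the level to gain from positivity is an idea of Iwaniec \cite{iw}. Our main new tool is Proposition \ref{second}, a basic lemma that holds for all polynomials and loses far less than the divisor bound. Because it is so general, it can be applied to $f$ with congruence conditions added at many split primes, and the second step becomes one use of the Cauchy--Schwarz inequality.

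Section 2 sets up the language of cosets and recalls Siegel's formula. Section 3 contains the local estimates. The second moment is bounded in Section 4, and Theorem \ref{main} is proved in Section 5. Theorems \ref{above} and \ref{below} are proved in Section 6. Section 7 treats sums of three squares with congruence conditions.

\section{Preliminaries}

Let $(V,Q)$ be a positive definite ternary quadratic space over $\q$, and write $\langle x,y\rangle=Q(x+y)-Q(x)-Q(y)$. As in \cite{cr}, the polynomial $Q(\bx+\bv)$ corresponds to a coset $X=L+v$ of a lattice $L$ on $V$. In Sections 2--5 we assume only that
\begin{equation}\label{integral}
Q(L)\subseteq\z,\qquad\langle v,L\rangle\subseteq\z .
\end{equation}
The discriminant $D$ is the determinant of $\langle\ ,\ \rangle$ on $L$. If $L^\#$ is the dual lattice, then $X\subseteq L^\#$ and $DL^\#\subseteq L$.

We fix a number $n\ge1$ that is represented by every $X_p$. Then $n\in Q(v)+\z$ and $\Delta=2nD$ is an integer. Put
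$$P=D\Delta\le\Delta^2,\qquad\Theta=\Delta^{1/\log\log\Delta},$$
and let $\chi$ be the quadratic character of $\q(\sqrt{-\Delta})$. Note that $P$ is even. Until the end of Section 5, $\Delta$ is sufficiently large and all implied constants are absolute. We write $\tau$ for the divisor function, $\omega$ for the number of prime divisors, and $e(t)=e^{2\pi it}$. The standard additive character of $\q_p$ is $e_p$, so that $e(t)=\prod_pe_p(t)$ for $t\in\q$.

Let $G=\SO(V)$, and let $\A$ be the ring of finite adeles. The genus of $X$ is $\{gX:g\in G(\A)\}$. The function
$$r(g)=\#\{x\in gX:Q(x)=n\}$$
is defined on the compact space $G(\q)\backslash G(\A)$, and $\E$ is integration against the invariant probability measure. Distinct $x,y\in gX$ satisfy $Q(x-y)\ge1$. Hence $r(g)\ll n^{3/2}$, and in particular $\lambda\le\Delta^2$.

Give $V_p$ the Haar measure for which $L_p$ has volume $1$. The measure $dx/dQ$ on $\{x\in X_p:Q(x)=n\}$ has total mass $\alpha_p>0$, the local density. Dividing by $\alpha_p$ gives a probability measure $\mu_p$. If $x$ and $y$ are independent with law $\mu_p$, then $Q(x-y)$ lies in $\z_p$ and has a density $\rho_p(u)$, which is locally constant away from $u=0$ and $u=4n$. At the real place $\alpha_\infty=4\pi\sqrt{2n/D}$, and $Q(x-y)$ is uniformly distributed on $(0,4n)$.

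We use Siegel's formula for one vector and for two, in the adelic form of \cite{weil62}, which allows congruence conditions. For $0<u<4n$, let $r_u(g)$ be the number of pairs $x,y\in gX$ with $Q(x)=Q(y)=n$ and $Q(x-y)=u$. Then
\begin{equation}\label{siegel}
\lambda=\alpha_\infty\prod_p\alpha_p,\qquad
\E\,r_u=\frac12\cdot\frac{\alpha_\infty^2}{4n}\prod_p\alpha_p^2\rho_p(u).
\end{equation}

\begin{lem}\label{good}
If $p\nmid P$, then $\alpha_p=1+\chi(p)/p$, and for integers $0<u<4n$ we have
$$\alpha_p^2\rho_p(u)\le1+\ord_p\big(u(4n-u)\big).$$
\end{lem}
\begin{proof}
Here $X_p=L_p$ is unimodular and $n$ is a unit, so the value of $\alpha_p$ is standard. If $Q(x)=n$, then $L_p=\z_px\perp W$ with $W$ binary and unimodular. A vector $y=sx+w$ satisfies $Q(y)=n$ and $Q(x-y)=u$ exactly when
\begin{equation}\label{sm}
s=s(u):=1-\frac u{2n},\qquad Q(w)=m(u):=\frac{u(4n-u)}{4n}.
\end{equation}
Thus $\alpha_p\rho_p(u)$ is the density of $m(u)$ on $W$, which is
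$$\Big(1-\frac{\chi(p)}p\Big)\sum_{0\le j\le\ord_pm(u)}\chi(p)^j .$$
Multiplying by $\alpha_p$ gives the claim.
\done\end{proof}

Let $\theta$ be the spinor norm. Averaging over spinor genera is the orthogonal projection of $L^2(G(\q)\backslash G(\A))$ onto the span of the characters $\psi\circ\theta$. Here $\psi$ runs over the characters of $\A^\times/\q_{>0}$ of order at most $2$. The next lemma is classical.

\begin{lem}\label{spinor}
If $\ord_pn$ is odd for some $p\nmid D$, then the average of $r$ over each spinor genus is $\lambda$.
\end{lem}
\begin{proof}
Fix $x\in V$ with $Q(x)=n$, and let $T$ be its stabilizer in $G$. By Witt's theorem, $\E(r\cdot\psi\circ\theta)$ is the integral of $\psi\circ\theta$ over the set of $g\in T(\q)\backslash G(\A)$ with $x\in gX$. This set is stable under $T(\A)$ on the left, and the spinor norms of $T(\A)$ are the local norms from $\q(\sqrt{-\Delta})$. So the integral vanishes unless $\psi=1$ or $\psi=\chi$. The set is also stable under $\SO(L_p)$ on the right, whose spinor norms include all units. Since $\chi$ is ramified at $p$, the integral vanishes for $\psi=\chi$ as well.
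\done\end{proof}

\begin{thm}[{\cite[Theorem 1.1]{openai}; see also \cite[Corollary 14.1]{liu}}]\label{qrh}
No Dirichlet $L$-function has a zero with real part greater than $\frac78$.
\end{thm}

\begin{lem}\label{primes}
Let $H$ be sufficiently large, and let $\psi$ be a primitive quadratic character of conductor at most $H^3$. Then $1/\log H\ll L(1,\psi)\ll\log H$. Moreover, $\psi$ takes each of the values $\pm1$ at no fewer than $(\log H)^2$ primes $\ell\le(\log H)^{10}$.
\end{lem}
\begin{proof}
The upper bound is elementary, and the lower bound holds whenever there is no exceptional zero \cite[Theorem 11.4]{mv}. By Theorem \ref{qrh} and the explicit formula,
$$\sum_{\ell\le x}\psi(\ell)\log\ell\ll x^{7/8}(\log x)(\log Hx)+(\log Hx)^2 .$$
This is $o(x)$ for $x=(\log H)^{10}$. Since only $O(\log H)$ primes divide the conductor, each value is taken at $\gg x/\log x$ primes up to $x$.
\done\end{proof}

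From \eqref{siegel} and Lemmas \ref{good} and \ref{primes} we obtain
\begin{equation}\label{lambda}
\lambda(\log\Delta)^{-2}\ll\alpha_\infty\prod_{p\mid P}\alpha_p\ll\lambda(\log\Delta)^2 .
\end{equation}

\section{Some Local Estimates}

In this section $p$ is a prime divisor of $P$ and $|\cdot|$ is the $p$-adic absolute value, except when it is applied to a complex number. We need two properties of $\rho_p$. Neither requires a classification of the cosets $X_p$.

\begin{lem}\label{constant}
Let $u$ be an integer with $0<u<4n$, and put $M(u)=4Pu(2\Delta-Du)$. Then $1\le M(u)\le4\Delta^4$, and $\rho_p$ is constant on $u+M(u)\z_p$.
\end{lem}
\begin{proof}
The bound follows from $2\Delta-Du=D(4n-u)$. Fix $x\in X_p$ with $Q(x)=n$. In the notation of \eqref{sm}, the density of $Q(x-y)$ at $u$ is a constant times the measure, for $dw/dQ$, of
$$S(u)=\{w\in x^\perp:Q(w)=m(u),\ s(u)x+w\in X_p\}.$$
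The constant does not depend on $u$. As $x^\perp$ is a plane, the measure $dw/dQ$ is unchanged by dilations.

Let $u'\in u+M(u)\z_p$. Then $m(u')/m(u)\in1+4P\z_p$, so this quotient equals $t^2$ with $t\in1+P\z_p$. Since $s(u)=1-uD/\Delta$, every $w\in S(u)$ satisfies $\Delta w\in L_p^\#$. Therefore $Pw\in L_p$ and $(t-1)w\in L_p$. We also have
$$(s(u')-s(u))x=\frac{u-u'}{\Delta}\,Dx\in L_p .$$
Hence $tS(u)\subseteq S(u')$, and in the same way $t^{-1}S(u')\subseteq S(u)$. The two sets have equal measure, and it remains to average over $x$.
\done\end{proof}

The second property is the decay of the Fourier transform of $\rho_p$. We prepare for it with two lemmas.

\begin{lem}\label{bessel}
Let $c$ be a function of modulus $1$ on $\q_p^\times/\q_p^{\times2}$. For $\delta>0$ and $m\in\q_p$,
$$J(m):=\int_{|a|>\delta}c(a)|a|^{-3/2}e_p(-an-m/a)\,da\ll\min\{\delta^{-1/2},|m|^{-1/2}\}.$$
\end{lem}
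\begin{proof}
The shell $|a|=p^j$ contributes $p^{-j/2}S_j$, where
$$S_j=\int_{\z_p^\times}c(p^{-j}t)\,e_p(At+B/t)\,dt,\qquad|A|=p^j|n|,\quad|B|=p^{-j}|m| .$$
The trivial bound on $S_j$ gives $J(m)\ll\delta^{-1/2}$. It also shows that the shells with $|B|\le1$ contribute $O(|m|^{-1/2})$.

Suppose that $|B|>1$, and write $\max\{|A|,|B|\}=p^k$. Then $S_j$ is a bounded combination of normalized Kloosterman sums, twisted by characters of order at most $2$. The bounds of Gauss, Sali\'e and Weil \cite[Chapters 11 and 12]{ik} give $S_j\ll p^{-k/2}\le|B|^{-1/2}$. So the shell contributes $O(|m|^{-1/2})$.

If $k\ge4$ and $|A|\ne|B|$, then $S_j=0$. Indeed, the elements of $1+p^{k-1}\z_p$ are squares, and multiplying $t$ by them changes the integrand by a nontrivial character of this group. At most four shells with $|B|>1$ remain.
\done\end{proof}

\begin{lem}\label{sublevel}
Let $h$ be a polynomial of degree at most $2$ in three variables over $\q_p$, with $h(0)\ne0$. For every $\eta>0$, the set of $z\in\z_p^3$ with $|h(z)|\le\eta|h(0)|$ has measure at most $2\eta^{1/2}$.
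\end{lem}
\begin{proof}
We may assume that $\eta<1$ and that the largest coefficient of $h$ is a unit. It suffices to bound the measure of the set where $|h|\le\eta$. If the quadratic part is nonzero modulo $p$, a change of basis makes the coefficient of $z_1^2$ a unit. For fixed $z_2,z_3$, the variable $z_1$ must then lie within $\eta^{1/2}$ of one of two roots. If the quadratic part vanishes modulo $p$ and some linear coefficient is a unit, then $h$ is an isometry in that variable, and the measure is at most $\eta$. In the remaining case the set is empty.
\done\end{proof}

For $\gamma\in\q_p$ put $\hat\rho_p(\gamma)=\iint e_p(\gamma Q(x-y))\,d\mu_p(x)\,d\mu_p(y)$.

\begin{prop}\label{decay}
If $|\gamma|=p^j$ with $j\ge0$, then
$$\alpha_p\hat\rho_p(\gamma)\ll(1+j+\ord_pP)\,|\Delta|^{-1/2}p^{-j}.$$
\end{prop}
\begin{proof}
We have $Q(x-y)=2n-\langle x,y\rangle$. Fix $x$ and put $w=-\gamma x$. It is enough to prove the stated bound for
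$$I=\alpha_p\int e_p(\langle w,y\rangle)\,d\mu_p(y).$$
Let $\Gamma(a)=\int_{X_p}e_p(aQ(y)+\langle w,y\rangle)\,dy$, so that $|\Gamma(a)|\le1$. The indicator function of $X_p$ is the average of $e_p(\langle z,y-v\rangle)$ over $z\in L_p^\#$. Completing the square, Weil's formula for the Fourier transform of a quadratic character \cite[\S14]{weil64} gives, for $a\ne0$,
$$\Gamma(a)=|D|^{-1/2}c(a)|a|^{-3/2}\int_{L_p^\#}e_p\Big(-\langle z,v\rangle-\frac{Q(w+z)}a\Big)\,dz .$$
Here $dz$ is the probability measure on $L_p^\#$. The factor $c(a)$ is the Weil index of $aQ$; it has modulus $1$ and depends only on the square class of $a$.

In particular $\Gamma$ is integrable, and Fourier inversion gives $I=\int_{\q_p}\Gamma(a)e_p(-an)\,da$. Put
$$R=|Q(w)|=p^{2j}|n|,\qquad\delta=|D|^{-1/2}R^{-1/2}\asymp|\Delta|^{-1/2}p^{-j}.$$
The range $|a|\le\delta$ contributes at most $\delta$ to $I$. By Lemma \ref{bessel},
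$$I\ll\delta+|D|^{-1/2}\int_{L_p^\#}\min\{\delta^{-1/2},|h(z)|^{-1/2}\}\,dz,\qquad h(z)=Q(w+z).$$
The region $|h|>R$ contributes at most $R^{-1/2}$ to the last integral. Since $|h(0)|=R$, Lemma \ref{sublevel} shows that the region $|h|\le\delta$ contributes at most $2R^{-1/2}$. The same is true of each shell $|h|=p^i$ with $\delta<p^i\le R$. As $|n|\le|2D|^{-1}$, there are $O(1+j+\ord_pP)$ such shells. Hence $I\ll(1+j+\ord_pP)\delta$.
\done\end{proof}

\section{Bounding the Second Moment}

For an integer $u$ with $0<u<4n$, put $\rho(u)=\prod_{p\mid P}\rho_p(u)$. We first show that $\rho$ is evenly distributed in arithmetic progressions, with an error governed by $\lambda$ itself.

\begin{lem}\label{progression}
There is an absolute constant $C_1$ such that, for every $d\ge1$ prime to $P$ and every integer $b$,
$$\sum_{\substack{0<u<4n\\ u\equiv b\bmod d}}\rho(u)=\frac{4n}d+O\Big(\Theta^{C_1}\frac n\lambda\Big).$$
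\end{lem}
\begin{proof}
For $q$ composed of primes dividing $P$, put
$$\hat\rho(a/q)=\prod_{p\mid P}\hat\rho_p(a/q),\qquad E_q(u)=\sum_{a\in(\z/q\z)^\times}\hat\rho(a/q)\,e(-au/q).$$
Then $E_q(u)$ is multiplicative in $q$, and $\sum_{j\le k}E_{p^j}(u)$ is the average of $\rho_p$ over $u+p^k\z_p$. By Lemma \ref{constant}, $E_q(u)=0$ unless $q\mid M(u)$. Therefore
\begin{equation}\label{expansion}
\rho(u)=\sum_{q\in\mathcal Q}E_q(u)\qquad(0<u<4n),
\end{equation}
where $\mathcal Q$ is the set of $q\le4\Delta^4$ composed of primes dividing $P$. Rankin's trick with $\sigma=1/\log\log\Delta$ gives
$$\#\mathcal Q\le(4\Delta^4)^\sigma\prod_{p\mid P}\Big(1+\frac1{\sigma\log p}\Big)\le\Theta^{O(1)},$$
because $\sum_{p\mid P}1/\log p\ll\log\Delta/(\log\log\Delta)^2$.

Let $q\in\mathcal Q$ and $\gcd(a,q)=1$. Apply Proposition \ref{decay} with $\gamma=a/q$ at the primes dividing $q$. At the other primes dividing $P$ we have $\hat\rho_p(a/q)=1=\hat\rho_p(1)$, and we apply it with $\gamma=1$. Multiplying these bounds and using \eqref{lambda} and the divisor bound, we find
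\begin{equation}\label{global}
|\hat\rho(a/q)|\le\frac{e^{O(\omega(P))}\tau(Pq)\sqrt\Delta}{q\prod_{p\mid P}\alpha_p}
\le\Theta^{O(1)}\frac{\alpha_\infty\sqrt\Delta}{q\lambda}\le\Theta^{O(1)}\frac n{q\lambda}.
\end{equation}

Now sum \eqref{expansion} over the progression. The term $q=1$ gives $4n/d+O(1)$, and $1\le\Theta^{O(1)}n/\lambda$ by \eqref{global}. For $q>1$, the sum of $e(-au/q)$ is at most the reciprocal of the distance from $ad/q$ to $\z$. Since $\gcd(d,q)=1$, these reciprocals add up to $O(q\log q)$ as $a$ varies. Thus each $q\in\mathcal Q$ with $q>1$ contributes at most $\Theta^{O(1)}n/\lambda$.
\done\end{proof}

\begin{prop}\label{second}
There is an absolute constant $C_2$ such that, for every coset satisfying \eqref{integral} and every $n\ge1$ with $\Delta$ sufficiently large and $\lambda\ge\Theta^{C_2}$,
$$\E\,r^2\le\lambda^2\exp\big(\sqrt{\log\Delta}\,\big).$$
\end{prop}
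\begin{proof}
Take $C_2=\max\{2C_1,80\}$. The pairs with $y=\pm x$ contribute at most $2\lambda$ to $\E\,r^2$. Every other pair has $u=Q(x-y)\in\z$ and $0<u<4n$. Let $m_u$ be the largest divisor of $u(2\Delta-Du)$ prime to $P$, so that $m_u\le\Delta^2$. By \eqref{siegel}, Lemma \ref{good} and \eqref{lambda},
\begin{equation}\label{moment}
\E\,r^2\ll\lambda+\frac{\lambda^2(\log\Delta)^4}{n}\sum_{0<u<4n}\rho(u)\tau(m_u).
\end{equation}

We bound $\tau(m_u)$ by small divisors, following Landreau \cite{la}. Put $Y=\lambda^{1/2}$, and write $m_u$ as a product of as few factors as possible, each of them either prime or at most $Y$. Any two of the factors have product greater than $Y$. So their number is at most
$$k=\Big\lfloor1+\frac{8\log\Delta}{\log\lambda}\Big\rfloor\le1+\frac1{10}\log\log\Delta .$$
Since $\tau$ is submultiplicative,
$$\tau(m_u)\le\sum_{d\mid m_u,\ d\le Y}(2\tau(d))^k .$$

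If $\gcd(d,P)=1$, then $4n$ is a unit modulo $d$. The condition $d\mid m_u$ therefore confines $u$ to $2^{\omega(d)}\le\tau(d)$ classes modulo $d$. For $d\le Y$, the sum in Lemma \ref{progression} is $O(n/d)$, because $\Theta^{C_1}\le\lambda^{1/2}$. Consequently
$$\sum_{0<u<4n}\rho(u)\tau(m_u)\ll n2^k\sum_{d\le Y}\frac{\tau(d)^{k+1}}d\le n2^k(1+\log Y)^{2^{k+1}}.$$
We have $2^{k+1}\le4(\log\Delta)^{1/10}$ and $Y\le\Delta$, so the right side is $O(n\exp((\log\Delta)^{1/5}))$. The proposition now follows from \eqref{moment}.
\done\end{proof}

\section{Bounding the Variance}

Put $F=r/\lambda$, and let $F_0$ be $F$ minus its average over spinor genera. The left side of the inequality in Theorem \ref{main} is $\|F_0\|^2$, the norm being that of $L^2(G(\q)\backslash G(\A))$. We write $(\ ,\ )$ for the inner product and $\pi$ for the action of $G(\A)$ by right translation.

Let $\ell\nmid P$ be a prime. Then $X_\ell=L_\ell$ has a basis $b_1,b_2,b_3$ in which $Q=x_1x_2+\kappa x_3^2$, with $\kappa$ a unit. Define an involution $w_\ell\in G(\q_\ell)$ by
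$$w_\ell b_1=\ell^{-1}b_2,\qquad w_\ell b_2=\ell b_1,\qquad w_\ell b_3=-b_3 .$$
It preserves the sublattice
$$L_\ell^*=L_\ell\cap w_\ell L_\ell=\{x\in L_\ell:\langle x,b_2\rangle\in\ell\z_\ell\},$$
which has index $\ell$ in $L_\ell$. If $N$ is a product of distinct such primes, let $X^*\subseteq X$ be the coset whose localization is $L_\ell^*$ for $\ell\mid N$ and $X_p$ for $p\nmid N$. It satisfies \eqref{integral} and has discriminant $DN^2$. A star will mark the objects attached to $X^*$ and $n$.

\begin{prop}\label{amplify}
Suppose that $N$ is a product of $k$ distinct primes $\ell\ge17$ with $\ell\nmid P$ and $\chi(\ell)=1$. Then $\lambda^*\ge\lambda/N$ and
$$\|F_0\|^2\le\Big(\frac34\Big)^k\|F^*\|^2 .$$
\end{prop}
\begin{proof}
Let $K=\prod_{\ell\mid N}\SO(L_\ell)$. The group $\SO(L_\ell)$ permutes the $\ell+1$ isotropic lines of $L_\ell/\ell L_\ell$ transitively. A vector $x\in L_\ell$ with $Q(x)=n$ is orthogonal to $1+\chi(\ell)=2$ of these lines. It follows that
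$$\int_Kr^*(gh)\,dh=r(g)\prod_{\ell\mid N}\frac2{\ell+1}.$$
This gives the bound for $\lambda^*$, and shows that $F$ is the projection of $F^*$ onto the $K$-invariant functions.

For $d\mid N$ let $w_d=\prod_{\ell\mid d}w_\ell$, and put $\Phi=\sum_{d\mid N}\pi(w_d)F_0$. The function $F^*$ is fixed by every $w_d$, and $F_0$ is fixed by $K$. Hence
\begin{equation}\label{corr}
(F^*,\Phi)=2^k(F^*,F_0)=2^k(F,F_0)=2^k\|F_0\|^2 .
\end{equation}

On $K$-invariant functions, $\pi(w_\ell)$ followed by averaging over $K$ is $T_\ell/(\ell+1)$, where $T_\ell$ is the usual Hecke operator. The group $G$ is the projective unit group of a definite quaternion algebra. By the Jacquet--Langlands correspondence \cite{jl}, every constituent of $L^2(G(\q)\backslash G(\A))$ other than the characters $\psi\circ\theta$ comes from a holomorphic cusp form of weight $2$. On such a constituent, $T_\ell$ has norm at most $2\sqrt\ell$, by the theorem of Eichler, Shimura and Igusa. Now $F_0$ is orthogonal to the characters, and $2\sqrt\ell/(\ell+1)\le\frac12$ for $\ell\ge17$. Since the $w_d$ form a group of order $2^k$, we obtain
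$$\|\Phi\|^2=2^k\sum_{d\mid N}(\pi(w_d)F_0,F_0)\le2^k\Big(\frac32\Big)^k\|F_0\|^2=3^k\|F_0\|^2 .$$
By \eqref{corr} and the Cauchy--Schwarz inequality, $4^k\|F_0\|^4\le3^k\|F_0\|^2\|F^*\|^2$.
\done\end{proof}

We can now prove Theorem \ref{main}, in the following form for cosets.

\begin{thm}\label{maincoset}
Let $X$ satisfy \eqref{integral} and let $n\ge1$. If $\Delta$ is sufficiently large and $\lambda\ge\Theta^{6C_2}$, then $\|F_0\|^2\le\lambda^{-1/(100\log\log\Delta)}$.
\end{thm}
\begin{proof}
Put
$$k=\Big\lfloor\frac{\log\lambda}{20\log\log\Delta}\Big\rfloor .$$
Both $k$ and $\omega(P)$ are $O(\log\Delta)$. So Lemma \ref{primes} provides $k$ primes $\ell\nmid P$ with $17\le\ell\le(\log\Delta)^{10}$ and $\chi(\ell)=1$. Their product $N$ is at most $\lambda^{1/2}$. It follows that
$$\Delta\le\Delta^*=\Delta N^2\le\Delta^3,\qquad\lambda^*\ge\lambda^{1/2}\ge\Theta^{3C_2}\ge(\Theta^*)^{C_2}.$$
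Thus Proposition \ref{second} applies to $X^*$, and Proposition \ref{amplify} yields
$$\|F_0\|^2\le\Big(\frac34\Big)^k\exp\big(\sqrt{3\log\Delta}\,\big).$$
Since $k\gg\log\Delta/(\log\log\Delta)^2$, the last factor is $e^{o(k)}$. The theorem follows because $\frac1{20}\log\frac43>\frac1{100}$.
\done\end{proof}

\section{Regular Families}

In this section $f$ is normalized, $X=L+v$ is the corresponding coset, and $D$ is sufficiently large in terms of $\eps$. There are $O(D^7)$ classes of normalized polynomials of discriminant $D$. Indeed, a reduced Gram matrix of $L$ has entries $O(D)$, and there are at most $D$ choices for $v$ in $L^\#/L$. The automorphism groups have bounded order, so every class in the genus of $f$ has weight $\gg D^{-7}$.

\medskip\noindent\textsc{Proof of Theorem \ref{above}.}
Let $n\ge D^{1+\eps}$ be admissible. A polynomial of degree at most $2$ in three variables over $\mathbb F_p$ that has a nonsingular zero has $\gg p^2$ of them. So condition (i) and Hensel's lemma give $\alpha_p\gg1$ for odd $p$. They also give $\alpha_2\gg1$. Since $n/D\ge(nD)^{\eps/3}$, it follows from \eqref{lambda} that
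$$\lambda\ge\Theta^{-O(1)}\sqrt{n/D}\ge\Delta^{\eps/7}.$$
By condition (ii), Lemma \ref{spinor} and Theorem \ref{main}, the classes that fail to represent $n$ have total weight at most
\begin{equation}\label{fail}
\Delta^{-\eps/(700\log\log\Delta)}.
\end{equation}

If $\log\Delta\ge(\log D)^2$, then \eqref{fail} is smaller than the weight of any class, so every class represents $n$. Otherwise $\log\log\Delta\le2\log\log D$. In that case the probability that all of the chosen classes miss $n$ is at most $\Delta^{-3000/1400}\le(2nD)^{-2}$. The sum of these bounds over all $n\ge1$ in $Q(v)+\z$ is less than $D^{-2}$.
\done

\medskip
The next proof uses the device, taken from \cite{co,cr}, of avoiding the values of a binary polynomial by a congruence at an inert prime.

\medskip\noindent\textsc{Proof of Theorem \ref{below}.}
Put $Y=D^{1-\eps}$, and let $X_i=L_i+v_i$, for $1\le i\le k$, represent the given classes. Fix $i$, and let $1\le\nu_1\le\nu_2\le\nu_3$ be the successive minima of $Q$ on $L_i$. Their product has the order of magnitude of $D$.

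Suppose first that $\nu_3\le D^{1-\eps/2}$. Then $\nu_1\nu_2\gg D^{\eps/2}$, and the number of $x\in X_i$ with $Q(x)\le2Y$ is
\begin{equation}\label{few}
\ll\prod_{j=1}^3\Big(1+\sqrt{Y/\nu_j}\Big)\ll Y^{1/2}+\frac Y{\sqrt{\nu_1\nu_2}}+\frac{Y^{3/2}}{\sqrt D}\ll YD^{-\eps/4}.
\end{equation}

Suppose next that $\nu_3>D^{1-\eps/2}$. Any two such vectors satisfy $Q(x-y)\le8Y<\nu_3$. So they all lie in one coset $x_i+W_i$, where $x_i\in X_i$ and $W_i$ is a binary sublattice of $L_i$ of determinant $d_i\ll D$. By Lemma \ref{primes} we can choose a prime $\ell_i\le(\log D)^{10}$ that is inert in $\q(\sqrt{-d_i})$ and does not divide $Dd_i$, with different primes for different $i$. Over $\z_{\ell_i}$ the lattice $W_i$ is unimodular and anisotropic. Completing the square, we find $m_i\in\z_{\ell_i}$ such that $Q(x)-m_i$ never has order $1$ for $x\in x_i+W_i$. Hence $X_i$ represents no $n\le2Y$ with
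\begin{equation}\label{avoid}
n\equiv m_i+\ell_i\bmod\ell_i^2 .
\end{equation}

It remains to find many admissible $n=Q(v)+t$ in $[Y,2Y]$, with $t\in\z$, that satisfy all the congruences \eqref{avoid}. To secure (ii), take one more prime $\ell_0\nmid D$ with $\ell_0\le(\log D)^{10}$, and require $n\equiv\ell_0$ mod $\ell_0^2$. For (i) there are three cases.
\begin{enumerate}
\item[(a)] If $p\nmid D$, the condition is automatic, because $X_p=L_p$ contains a hyperbolic plane.
\item[(b)] Since $f$ is normalized, its gradient is not divisible by $4$ at some integral point. By Hensel's lemma, the condition at $2$ holds for all $t$ in some class modulo $8$.
\item[(c)] If $p$ is odd and divides $D$, then $f-f(0)$ is nonconstant modulo $p$ on some line. Hence there are $a_p\in\z$ and $\eta_p=\pm1$ such that the condition at $p$ holds whenever $\big(\frac{t-a_p}p\big)=\eta_p$.
\end{enumerate}
By the Chinese Remainder Theorem we may take all the $a_p$ equal. The congruences at $2$ and at the $\ell_i$ place $t$ in one class modulo an integer $M\le8(\log D)^{20(k+1)}\le D^{\eps/10}$. Expanding the conditions (c) in characters and using the P\'olya--Vinogradov inequality, we see that the number of suitable $n$ is
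$$\frac YM\prod_{p\mid D,\ p>2}\frac{p-1}{2p}+O\big(D^{1/2+o(1)}\big)\ge YD^{-\eps/5}.$$
By \eqref{few}, only $O(kYD^{-\eps/4})$ of them are represented by one of the $X_i$.
\done

\medskip
Call a set of classes in one genus a \emph{regular family} if every positive number represented by the genus over all $\z_p$ is represented by one of its members. A regular polynomial is a regular family with one member. Theorem \ref{below} and the count of classes above give the following extension of \cite[Theorem 1.2]{cr}.

\begin{cor}
A regular family of normalized positive ternary quadratic polynomials of large discriminant $D$ has $\gg\log D/\log\log D$ members. In particular, for each $k$ there are only finitely many regular families with $k$ members, all conductors taken together.
\end{cor}

\section{Sums of Three Squares}

We end by making Theorem \ref{main} explicit in a family in which the conductor grows. The result removes the hypothesis $n\equiv\pm1$ mod $5$ from the theorem of Ellenberg, Michel and Venkatesh quoted in the introduction. Let $\mathcal S_n(q)$ be the set of solutions of $x_1^2+x_2^2+x_3^2\equiv n$ mod $q$. For $\bv\in\mathcal S_n(q)$, let $r_3(n;\bv)$ be the number of integral solutions of $x_1^2+x_2^2+x_3^2=n$ that reduce to $\bv$, and let $r_3(n)$ be the total number of integral solutions.

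\begin{cor}
Let $\eps>0$, and let $n\not\equiv7$ mod $8$ be squarefree and sufficiently large in terms of $\eps$. If $\gcd(q,2n)=1$ and $q\le n^{1/4-\eps}$, then
$$\frac1{\#\mathcal S_n(q)}\sum_{\bv\in\mathcal S_n(q)}\left(\frac{r_3(n;\bv)\,\#\mathcal S_n(q)}{r_3(n)}-1\right)^2\le n^{-\eps/(200\log\log n)}.$$
\end{cor}
\begin{proof}
Consider the cosets $q\z^3+\bv$, with the form $(x_1^2+x_2^2+x_3^2)/q$ and the target $n/q$. They satisfy \eqref{integral}, with $D=8q^3$ and $\Delta=16nq^2$. The group $\prod_p\SO_3(\z_p)$ acts transitively on $\mathcal S_n(q)$, and $G(\A)=G(\q)\prod_p\SO_3(\z_p)$ because $\z^3$ has class number one. So these cosets lie in one genus, and $\E$ is the uniform average over $\bv$. We have
$$\lambda=\frac{r_3(n)}{\#\mathcal S_n(q)}\ge\frac{n^{1/2-o(1)}}{q^2}\ge n^\eps .$$
Any odd prime factor of $n$ satisfies the hypothesis of Lemma \ref{spinor}, and Theorem \ref{maincoset} gives the result.
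\done\end{proof}

The exponent $\frac14$ cannot be increased, since for $q>n^{1/4+\eps}$ there are far more residue classes than integral solutions.

\end{document}
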